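# Gaussian saturation with a universal remainder, and the inverse Brascamp–Lieb inequality without log-concavity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nakamura and Tsuji proved two Gaussian saturation theorems, one for generalized Legendre duality and one for the inverse Brascamp–Lieb inequality. We strengthen both. For the first, we show that the deficit controls the squared L¹ distance to a nearly extremal Gaussian tuple. The constant is 1/80 for every datum and every dimension, and no symmetry is needed. This gives dimension-free stability for the Blaschke–Santaló and Kolesnikov–Werner inequalities. For the second, we remove log-concavity and allow arbitrary linear maps and exponents of both signs, as Nakamura and Tsuji predicted.

## 1. Introduction

### Notation

Write $g_A(x)=e^{-\langle Ax,x\rangle/2}$. Let $\gamma_{b,K}$ be the Gaussian density with mean $b$ and covariance $K$, and put $\gamma_K=\gamma_{0,K}$. Norms of matrices and tensors are Hilbert–Schmidt norms.

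An *input* is a Borel function $f:\mathbb R^n\to[0,\infty)$ with $0<\int f<\infty$ that is even or has a finite first moment. We put $\hat f=f/\int f$. The *barycenter* of $f$ is the mean of $\hat f$, taken to be $0$ if $f$ is even.

We write $h$ for differential entropy and $D(\cdot\|\cdot)$ for relative entropy. If $\mu$ has mean $b$ and covariance $K$, put
$$D(\mu)=D(\mu\|\gamma_{b,K})=h(\gamma_K)-h(\mu).$$
We use Pinsker's inequality in the form $\|\mu-\nu\|_1^2\le 2D(\mu\|\nu)$.

Fix $E=\bigoplus_{i=1}^m\mathbb R^{n_i}$ of dimension $N$, weights $c_i>0$, and a quadratic form $Q(x)=\langle Qx,x\rangle$ on $E$. A tuple of inputs $f=(f_i)$ is *admissible* if
$$\prod_i f_i(x_i)^{c_i}\le e^{-Q(x)}\qquad(x\in E).$$
Let $\mathcal A$ be the set of tuples $A=(A_i)$ of positive definite matrices for which $g_A=(g_{A_i})$ is admissible. Set
$$M=\sup_{A\in\mathcal A}\sum_i c_i\log\int g_{A_i}.$$
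We assume $M<\infty$, since otherwise there is no inequality to study. If $f$ is admissible with barycenters $b=(b_i)$, its *deficit* is
$$\delta(f)=M-Q(b)-\sum_i c_i\log\int f_i .$$

### Previous results

*Generalized Legendre duality.* Nakamura and Tsuji [NT1, Theorem 1.1] proved $\delta(f)\ge0$ for even inputs. Courtade and Wang [CW] proved it without symmetry and found the equality cases for Wasserstein barycenter data. The conjecture of Kolesnikov and Werner [KW] for general profiles was proved for even functions, with equality cases, in [MB]. I know of no stability estimate or description of equality for general data.

*Stability of the Blaschke–Santaló inequality.* Barthe, Böröczky and Fradelizi [BBF] proved stability of the functional inequality with exponent $1/(129n^2)$. Böröczky, Patsalos and Saroglou [BPS] obtained the optimal exponent for origin-symmetric convex bodies, with a dimension-dependent constant.

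*Inverse Brascamp–Lieb inequalities.* Barthe and Wolff [BW] proved Gaussian saturation under a signature condition on the kernel. Without that condition, it is known for log-concave inputs that are even [NT1, Theorem 1.3], [Mi] or centered [NT2]. Milman, Nakamura and Tsuji [MNT] proved a forward–reverse version, again for log-concave inputs.

### New results

**Theorem 1.** *Let $f$ be admissible, with barycenters $b_i$.*

(a) *We have*
$$\delta(f)\ \ge\ \inf_{A\in\mathcal A}\Big\{\delta(g_A)+\frac1{80}\sum_i c_i\,\big\|\hat f_i-\gamma_{b_i,A_i^{-1}}\big\|_1^2\Big\}.$$

(b) *If the $f_i$ are log-concave, then $\delta(f)\ge\frac1{10}\sum_i c_i\,D(\hat f_i)$.*

The constants do not depend on $m$, $n_i$, $c_i$ or $Q$. Gaussian extremizers need not exist or be unique. The exponent 2 in (a) is optimal (Section 4), but the constants are not claimed to be.

Part (a) also settles equality: *if $\delta(f)=0$, then $\hat f_i=\gamma_{b_i,A_i^{-1}}$ a.e. for some $A\in\mathcal A$ with $\delta(g_A)=0$.* Indeed, if centered Gaussian densities converge in $L^1$, their covariances converge to a positive definite matrix.

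**Corollary 2 (Blaschke–Santaló).**

(a) *If inputs $f_1,f_2$ on $\mathbb R^n$ satisfy $f_1(x)f_2(y)\le e^{-\langle x,y\rangle}$ and $b_1=0$, then*
$$\log\frac{(2\pi)^n}{\int f_1\int f_2}\ge\frac1{82}\inf_{K>0}\Big(\|\hat f_1-\gamma_K\|_1^2+\|\hat f_2-\gamma_{b_2,K^{-1}}\|_1^2\Big).$$

(b) *If $\Omega\subset\mathbb R^n$ is a convex body with centroid $0$, there is a centered ellipsoid $\mathcal E$ of the same volume such that*
$$\log\frac{|B_2^n|^2}{|\Omega||\Omega^\circ|}\ \ge\ \frac n{10}\log\frac{L_\Omega}{L_{B_2^n}}\ \ge\ \frac1{20}\Big(\frac{|\Omega\triangle\mathcal E|}{|\Omega|}\Big)^2 .$$
*Here $L_\Omega=(\det\operatorname{Cov}\Omega)^{1/2n}|\Omega|^{-1/n}$ is the isotropic constant.*

Part (b) removes both the symmetry assumption and the dependence on dimension from the Blaschke–Santaló stability theorem of [BPS].

**Corollary 3 (Kolesnikov–Werner).** *Let $m\ge3$. Suppose inputs $f_1,\dots,f_m$ on $\mathbb R^n$ have barycenter $0$ and satisfy $\prod_i f_i(x_i)\le\exp\big(-\frac1{m-1}\sum_{i<j}\langle x_i,x_j\rangle\big)$. Then*
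$$\prod_i\int f_i\le(2\pi)^{mn/2}\exp\Big(-\frac1{280}\sum_i\|\hat f_i-\gamma_I\|_1^2\Big).$$

For the last result, let $Q$ be any quadratic form on a Euclidean space $H$. Let $B_i:H\to\mathbb R^{n_i}$ ($1\le i\le m$) and $L_j:H\to\mathbb R^{k_j}$ ($1\le j\le l$, with $l=0$ allowed) be linear surjections, and let $c_i,d_j>0$. For inputs $f_i$ and positive integrable Borel functions $u_j$, put
$$J(f,u)=\frac{\int_H e^{Q(x)}\prod_i f_i(B_ix)^{c_i}\prod_j u_j(L_jx)^{-d_j}\,dx}{\prod_i(\int f_i)^{c_i}\prod_j(\int u_j)^{-d_j}} .$$
Let $I_G$ be the infimum of $J$ over centered Gaussians.

**Theorem 4.** *If $I_G<\infty$, then $J(f,u)\ge I_G$ whenever every $f_i$ has barycenter $0$.*

This confirms the prediction in [NT1, §1.2] that evenness alone gives saturation for every datum, and shows that centering the $f_i$ is enough.

The proviso $I_G<\infty$ is necessary. Take $H=\mathbb R^2$, $Q=0$, $l=0$ and $B_1x=B_2x=x_1$. Then $I_G=\infty$, while even inputs with disjoint supports give $J=0$.

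Theorem 4 concerns Lebesgue reference measures. The versions in [Mi, MNT] with Gaussian reference measures use a smaller family of test Gaussians, and log-concavity cannot be dropped there.

### Methods and credit

For Theorem 1 we run Eldan's stochastic localization [El] on all inputs at once. The Brownian motions are correlated according to the Gaussian problem for the current covariances. Martingale couplings were used for central limit theorems in [EMZ], and a different one was used for the symmetrized Talagrand inequality in [CFM].

Theorem 4 builds on the entropic doubling argument of [LCCV, CW] and on Lukacs's characterization of the Gaussian [Lu].

Apart from standard facts, we use one external result, and only for Theorem 1.

**Theorem L** (Letwin [Le, Theorem 1.2]). *If $X$ is isotropic and log-concave and $S$ is a symmetric matrix, then $\operatorname{Var}\langle SX,X\rangle\le8|S|^2$.*

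Using instead Klartag's bound $C\log n$ for the Poincaré constant [Kl], the same proof gives Theorem 1 with constants of order $1/\log(1+\max_i n_i)$.

## 2. Two lemmas

We will use an elementary fact:

(F) If $S\ge0$ and $Q$ is negative definite on $\ker S$, then $Q-sS<0$ for all large $s$.

It shows that $M<\infty$ forces the diagonal blocks to satisfy $Q_{ii}\ge0$. Suppose, say, that $Q(v)<0$ with $v\in\mathbb R^{n_1}$, and let $P$ be the projection of $\mathbb R^{n_1}$ onto $v^\perp$. Take $A_1=sP+\varepsilon I$ and $A_i=sI$ for $i\ge2$. For a fixed large $s$, this tuple is admissible for all $\varepsilon>0$. Letting $\varepsilon\to0$ gives $M=\infty$.

**Lemma 5.** *Fix $\varepsilon>0$. To each tuple $K=(K_i)$ of positive definite matrices one can assign, smoothly in $K$, a matrix $\Sigma(K)>0$ on $E$ and a tuple $A(K)\in\mathcal A$ such that*
$$\Sigma_{ii}=K_i,\qquad \operatorname{tr}(Q\Sigma)=\tfrac12\sum_i c_i\operatorname{tr}(A_iK_i)-\varepsilon N .$$

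*Proof.* Maximize $\operatorname{tr}(Q\Sigma)+\varepsilon\log\det\Sigma$ over the bounded convex set $\{\Sigma>0:\Sigma_{ii}=K_i\}$. The objective tends to $-\infty$ at the boundary and has negative definite Hessian. So the maximizer exists, is unique, and is smooth in $K$ by the implicit function theorem.

Stationarity in the off-diagonal blocks says that
$$Q+\varepsilon\Sigma^{-1}=\tfrac12\operatorname{diag}(c_iA_i)$$
for some symmetric matrices $A_i$. They are positive definite because $Q_{ii}\ge0$, and admissible because $\Sigma^{-1}>0$. Multiply by $\Sigma$ and take the trace. ∎

For $Y\sim\nu$ with mean $a$ and covariance $C$, let $T(\nu)=\mathbb E\,(C^{-1/2}(Y-a))^{\otimes3}$. Denote the matrix slices of this tensor by $T_1,\dots,T_n$.

**Lemma 6.** *If $\nu$ is a compactly supported log-concave density on $\mathbb R^n$, then $|T(\nu)|^2\le8n$ and $|T(\nu)|^2\le36\,D(\nu)$.*

*Proof.* By affine invariance we may assume that $X\sim\nu$ is isotropic. Let $X_s=e^{-s}X+\sqrt{1-e^{-2s}}\,G$, where $G$ is an independent standard Gaussian. Define a vector field $q$ by $q_k(x)=\langle T_kx,x\rangle-\operatorname{tr}T_k$.

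Expanding $\langle T_kX_s,X_s\rangle$ gives three uncorrelated terms. With $r=e^{-2s}$, Theorem L yields
$$\mathbb E|q(X_s)|^2\le\big(8r^2+4r(1-r)+2(1-r)^2\big)|T|^2=(2+6e^{-4s})|T|^2 .$$
Also $\mathbb E\langle q(X_s),X_s\rangle=e^{-3s}|T|^2$. At $s=0$, Cauchy–Schwarz gives $|T|^2\le8n$.

For $s>0$, let $p_s$ be the density of $X_s$ and put $\rho_s=\nabla\log(p_s/\gamma_I)$. Since $\operatorname{div}q$ is linear, it has mean zero, and integration by parts gives
$$\mathbb E\langle q(X_s),\rho_s(X_s)\rangle=e^{-3s}|T|^2 .$$
By de Bruijn's identity and Cauchy–Schwarz,
$$D(\nu)=\int_0^\infty\mathbb E|\rho_s(X_s)|^2ds\ge|T|^2\int_0^\infty\frac{e^{-6s}\,ds}{2+6e^{-4s}}\ge\frac{|T|^2}{6(2+6\cdot\frac35)}\ge\frac{|T|^2}{36}.$$
The second inequality is Jensen's, for the probability measure $6e^{-6s}ds$. ∎

## 3. Proof of Theorem 1

### Step 1. Reduction to log-concave measures

We may assume that each $f_i$ is bounded with bounded support. Indeed, replacing $f_i$ by $\min(f_i,R)1_{\{|x|\le R\}}$ preserves admissibility and log-concavity. As $R\to\infty$, the deficit converges and the recentered densities converge in $L^1$. In the log-concave case $D(\hat f_i)$ converges too.

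Let $V_i=-\log f_i$, and let $U_i\le V_i$ be its lower semicontinuous convex envelope. It is bounded below and equals $+\infty$ outside a ball. If $Y_i$ are independent, finitely supported random vectors with means $x_i$, then
$$\sum_i c_i\mathbb EV_i(Y_i)\ge\mathbb EQ(Y)=Q(x)+\sum_i\operatorname{tr}(Q_{ii}\operatorname{Cov}Y_i)\ge Q(x).$$
Taking infima and then lower limits gives
$$\sum_i c_iU_i(x_i)\ge Q(x)\qquad(x\in E).\tag{1}$$

The point $b_i$ lies in the interior of $\{U_i<\infty\}$. Hence $y\mapsto\int e^{\langle y,x-b_i\rangle-U_i(x)}dx$ attains its minimum $z_i$ at some $y_i$. The density
$$\nu_i=z_i^{-1}e^{\langle y_i,x-b_i\rangle-U_i}$$
is log-concave and compactly supported, with mean $b_i$. Since $U_i\le V_i$ and $\hat f_i$ also has mean $b_i$,
$$\log\int f_i+D(\hat f_i\|\nu_i)\le\log z_i=h(\nu_i)-\int U_i\nu_i.\tag{2}$$
If $f_i$ is log-concave, then $\nu_i=\hat f_i$ a.e.

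### Step 2. Coupled localization

Fix $\varepsilon>0$ and the maps of Lemma 5. Given a vector $\theta^i$ and a symmetric matrix $\Lambda^i$, consider the probability density proportional to
$$e^{\langle\theta^i,x\rangle-\langle\Lambda^ix,x\rangle/2}\nu_i(x).$$
Its mean $a^i$, covariance $C^i>0$ and entropy are smooth functions of $(\theta^i,\Lambda^i)$.

Let $W$ be a Brownian motion on $E$. Starting from $\theta^i_0=0$ and $\Lambda^i_0=0$, solve
$$d\theta^i_t=(C^i_t)^{-1}(a^i_t\,dt+dZ^i_t),\qquad d\Lambda^i_t=(C^i_t)^{-1}dt,$$
where
$$K^i_t=e^tC^i_t,\qquad dZ_t=\big(e^{-t}\Sigma(K_t)\big)^{1/2}dW_t .$$
The coefficients are smooth, so a solution exists up to an explosion time $\zeta$. The corresponding densities $\nu^i_t$ are log-concave, because $\Lambda^i_t\ge0$.

The quadratic variation of $Z^i$ is $C^i_t\,dt$. Hence $dW^i=(C^i_t)^{-1/2}dZ^i$ defines a standard Brownian motion on $\mathbb R^{n_i}$. Drop the index $i$, so that $W$ now means $W^i$, and write $T=T(\nu_t)$. Itô's formula gives
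$$d\nu_t(x)=\nu_t(x)\,\langle C_t^{-1/2}(x-a_t),dW_t\rangle .$$
It follows that $da_t=dZ_t$ and $dC_t=\sum_kC_t^{1/2}T_kC_t^{1/2}dW_{t,k}-C_t\,dt$. Therefore
$$dK_t=\sum_kK_t^{1/2}T_kK_t^{1/2}dW_{t,k},\qquad d\log\det K_t=\sum_k\operatorname{tr}T_k\,dW_{t,k}-\tfrac12|T|^2dt.\tag{3}$$
Applying Itô's formula to $\nu_t\log\nu_t$ and integrating in $x$ also gives
$$dh(\nu_t)=d(\text{local martingale})-\tfrac n2\,dt.\tag{4}$$

Since $|T|^2\le8n$, (3) shows that $\log\det C_t$ is a.s. bounded on bounded subintervals of $[0,\zeta)$. Compact support bounds $a_t$ and $C_t$, so $C_t^{-1}$ is also bounded on such intervals. Thus no $(\theta^i,\Lambda^i)$ explodes in finite time, and $\zeta=\infty$.

We record three consequences.

- $a_t$ is a bounded martingale.
- $\mathbb EK_t=K_0$, since $K_t$ is a local martingale that is bounded on finite intervals.
- $\mathbb E\nu_t=\nu$ a.e. Indeed, $\nu_t(x)$ is a nonnegative local martingale, so $\mathbb E\nu_t\le\nu$, and both sides have mass one.

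### Step 3. The entropy gain

Still omitting $i$, put $\varphi(t)=\mathbb Eh(\gamma_{K_t})-h(\nu)$, so that $\varphi(0)=D(\nu)$.

By (4), $h(\nu_t)+nt/2$ is a local martingale. It is bounded above on finite intervals because the support is compact, so its expectation is at least $h(\nu)$. Since
$$h(\gamma_{K_t})=D(\nu_t)+h(\nu_t)+nt/2,$$
we obtain $\varphi(t)\ge\mathbb ED(\nu_t)$. By (3) and Lemma 6, $\varphi$ is Lipschitz and, for a.e. $t$,
$$\varphi'(t)=-\tfrac14\mathbb E|T(\nu_t)|^2\ge-9\,\mathbb ED(\nu_t)\ge-9\varphi(t).$$
Hence $\varphi(t)\ge e^{-9t}D(\nu)$.

Let $\tau$ be an independent exponential time of mean one. By (3), $h(\gamma_{K^i_\tau})$ is integrable, and
$$\beta_i:=\mathbb Eh(\gamma_{K^i_\tau})-h(\nu_i)\ge\tfrac1{10}D(\nu_i).\tag{5}$$
Since $\mathbb EK^i_\tau=K^i_0$, we also have
$$\mathbb ED(\gamma_{K^i_\tau}\|\gamma_{K^i_0})=h(\gamma_{K^i_0})-\mathbb Eh(\gamma_{K^i_\tau})=D(\nu_i)-\beta_i\le9\beta_i.\tag{6}$$

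### Step 4. Using admissibility

Let $a_t=(a^i_t)\in E$. By Jensen's inequality, (1) and Itô's formula,
$$\sum_ic_i\int U_i\nu_i=\mathbb E\sum_ic_i\int U_i\nu^i_t\ge\mathbb EQ(a_t)=Q(b)+\int_0^te^{-s}\,\mathbb E\operatorname{tr}\big(Q\Sigma(K_s)\big)\,ds .$$
Let $A=A(K_\tau)$, a random element of $\mathcal A$. Lemma 5 and monotone convergence as $t\to\infty$ give
$$\sum_ic_i\int U_i\nu_i\ge Q(b)-\varepsilon N+\tfrac12\,\mathbb E\sum_ic_i\operatorname{tr}(A_iK^i_\tau).$$
Insert the identity
$$\tfrac12\operatorname{tr}(AK)=h(\gamma_K)-\log\int g_A+D(\gamma_K\|\gamma_{A^{-1}})\tag{7}$$
and combine with (2). The result is
$$\delta(f)+\varepsilon N\ge\mathbb E\,\delta(g_A)+\sum_ic_i\Big[D(\hat f_i\|\nu_i)+\beta_i+\mathbb ED(\gamma_{K^i_\tau}\|\gamma_{A_i^{-1}})\Big].\tag{8}$$
Every term on the right is nonnegative. Part (b) follows from (5) by letting $\varepsilon\to0$.

For (a), fix $i$. Let $r_1,\dots,r_4$ be the $L^1$ distances between consecutive members of the list
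$$\hat f_i,\qquad\nu_i,\qquad\gamma_{b_i,K^i_0},\qquad\gamma_{b_i,K^i_\tau},\qquad\gamma_{b_i,A_i^{-1}} .$$
Pinsker's inequality with (5) and (6) gives $r_2^2\le20\beta_i$ and $\mathbb Er_3^2\le18\beta_i$. By Pinsker again and Cauchy–Schwarz, the bracket in (8) is at least
$$\mathbb E\Big[\frac{r_1^2}2+\frac{r_2^2}{40}+\frac{r_3^2}{36}+\frac{r_4^2}2\Big]\ge\frac{\mathbb E(r_1+r_2+r_3+r_4)^2}{80}\ge\frac1{80}\,\mathbb E\|\hat f_i-\gamma_{b_i,A_i^{-1}}\|_1^2 .$$
Bound the resulting expectation in (8) below by the infimum over $\mathcal A$, and let $\varepsilon\to0$. ∎

## 4. The corollaries and optimality

**Proof of Corollary 2(a).** Here $\mathcal A=\{A_2\ge A_1^{-1}\}$ and $M=n\log2\pi$. For $A\in\mathcal A$ we have $\operatorname{tr}(A_1^{-1}A_2^{-1})\le n$, so
$$\delta(g_A)=\tfrac12\log\det(A_1A_2)\ge D(\gamma_{A_2^{-1}}\|\gamma_{A_1})\ge\tfrac12\|\gamma_{A_2^{-1}}-\gamma_{A_1}\|_1^2 .$$
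Apply Theorem 1(a), take $K=A_1^{-1}$, and use $r^2/80+s^2/2\ge(r+s)^2/82$. ∎

**Proof of Corollary 2(b).** Take $f_1=e^{-\|x\|_\Omega^2/2}$ and $f_2=e^{-\|x\|_{\Omega^\circ}^2/2}$, where $\|\cdot\|_\Omega$ is the gauge. This pair is admissible and log-concave. Polar integration shows that $b_1=0$ and
$$\int f_1=(2\pi)^{n/2}\frac{|\Omega|}{|B_2^n|},\qquad h(\hat f_1)=\log\int f_1+\frac n2,\qquad\operatorname{Cov}\hat f_1=(n+2)\operatorname{Cov}\Omega .$$
Thus $\delta(f)$ is the left side of (b). Moreover, $D(\hat f_1)-n\log L_\Omega$ depends only on $n$, and $D(\hat f_1)=0$ for the ball. So $D(\hat f_1)=n\log(L_\Omega/L_{B_2^n})$, and Theorem 1(b) gives the first inequality.

Let $K=\operatorname{Cov}\hat f_1$, and let $\mathcal E$ be the dilate of $K^{1/2}B_2^n$ with volume $|\Omega|$. Write $\rho_\Omega,\rho_{\mathcal E}$ for the radial functions. The map $x\mapsto x/|x|$ sends $\hat f_1$ and $\gamma_K$ to the spherical densities $\rho_\Omega^n/(n|\Omega|)$ and $\rho_{\mathcal E}^n/(n|\Omega|)$. Therefore
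$$|\Omega\triangle\mathcal E|/|\Omega|\le\|\hat f_1-\gamma_K\|_1\le\sqrt{2D(\hat f_1)},$$
which is the second inequality. ∎

**Proof of Corollary 3.** Let $A\in\mathcal A$ and write $A_i^{-1/2}=e^{H_i}$. Test admissibility at $x_i=e^{H_i}v$ and sum over $v$ in an orthonormal basis. With the Golden–Thompson inequality, this gives
$$\sum_{i<j}\big(\operatorname{tr}e^{H_i+H_j}-n\big)\le\sum_{i<j}\big(\operatorname{tr}(e^{H_i}e^{H_j})-n\big)\le0 .$$
Put $\omega(u)=e^u-1-u$, which is at least $e^{-1}\min(u^2,1)$. Put $d(H)=\min(|H|,1)$. Then
$$\tfrac12\sum_i\log\det A_i=-\frac1{m-1}\sum_{i<j}\operatorname{tr}(H_i+H_j)\ge\frac1{m-1}\sum_{i<j}\operatorname{tr}\omega(H_i+H_j)\ge\frac{\sum_{i<j}d(H_i+H_j)^2}{e(m-1)} .$$
Since $A_i=I$ is admissible, it follows that $M=\frac{mn}2\log2\pi$ and that the left side equals $\delta(g_A)$.

For distinct $i,j,k$ we have
$$2H_i=(H_i+H_j)+(H_i+H_k)-(H_j+H_k).$$
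The function $d$ is subadditive. Squaring and averaging over triples gives
$$\sum_id(2H_i)^2\le\frac{18}{m-1}\sum_{i<j}d(H_i+H_j)^2 .$$

Along the path $p_t=\gamma_{\exp(2tH_i)}$, the score $\partial_t\log p_t$ has mean zero and variance $|2H_i|^2/2$. Hence
$$\|\gamma_{A_i^{-1}}-\gamma_I\|_1\le\min(2,|2H_i|)\le2d(2H_i).$$
Since $72e<200$, we conclude that $\delta(g_A)\ge\frac1{200}\sum_i\|\gamma_{A_i^{-1}}-\gamma_I\|_1^2$. Now apply Theorem 1(a) and $r^2/80+s^2/200\ge(r+s)^2/280$. ∎

**Optimality of the exponent.** Let $u\in C_c^\infty(\mathbb R)$ be even and nonzero, and put $V=x^2/2+\varepsilon u$. Its Legendre transform is $V^*=x^2/2-\varepsilon u+O(\varepsilon^2)$, uniformly in $x$. So the pair $f=(e^{-V},e^{-V^*})$ has deficit $O(\varepsilon^2)$.

Outside the support of $u$, the density $\hat f_1$ is proportional to $\gamma_1$. If $\|\hat f_1-\gamma_K\|_1=o(\varepsilon)$ along a sequence, this forces $K=1+o(\varepsilon)$, and hence $\|\hat f_1-\gamma_1\|_1=o(\varepsilon)$. That is false, because $u$ is not constant. So the distance to centered Gaussians is of order $\varepsilon$, and the exponent 2 cannot be lowered.

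## 5. Proof of Theorem 4

### Step 1. Linear reductions

We may assume $0<I_G<\infty$. Finiteness of $J$ on one Gaussian tuple implies that $Q$ is negative definite on $E_0=\bigcap_i\ker B_i$.

Positivity of $I_G$ rules out the following situation.

(∗) For some index $i$ and some nonzero $v\in\mathbb R^{n_i}$, the form $Q$ is negative definite on the subspace $\{x:B_ix\in\mathbb Rv,\ B_{i'}x=0\text{ for }i'\ne i\}$.

To see this, assume (∗). Choose $r>0$ so small that $Q+\frac r2\sum_jd_j|L_jx|^2$ is still negative definite on that subspace, and take $u_j=g_{rI}$. Let $P$ be the projection onto $v^\perp$. Take $f_i=g_{sP+\varepsilon I}$ and $f_{i'}=g_{sI}$ for $i'\ne i$. By (F), for a fixed large $s$ the numerator of $J$ stays bounded as $\varepsilon\to0$. Since $\int f_i\to\infty$, we get $I_G=0$.

It follows that $B=(B_i):H\to E$ is onto. Otherwise $\sum_i\langle\xi_i,B_ix\rangle\equiv0$ with some $\xi_i\ne0$. For $v=\xi_i$, the subspace in (∗) is then $E_0$, so (∗) holds.

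Use $B$ to identify the $Q$-orthogonal complement of $E_0$ with $E$. A linear change of variables multiplies $J$ and $I_G$ by the same constant, so we may assume
$$H=E_0\oplus E,\qquad B_ix=x_i,\qquad Q(x)=-|x_0|^2+Q'(x_1,\dots,x_m).$$
The failure of (∗) now gives $Q_{ii}\ge0$ for $i\ge1$.

Set $L_0=\mathrm{id}_H$ and $d_0=1$. From now on, sums over $j$ include $j=0$, and $i$ runs from $1$ to $m$.

Let $\mathcal P$ be the set of tuples $\mu=(\mu_i)$ of centered densities with finite entropy and finite covariances $K_i$. Let $\Pi(\mu)$ be the set of square-integrable random vectors $X$ in $H$ with $X_i\sim\mu_i$. For $0\le\eta\le1$ and an independent standard Gaussian $G$ on $H$, put
$$F_\eta(X)=\mathbb EQ(X)+\sum_jd_j\,h\big(L_j(X+\sqrt\eta\,G)\big),\qquad F_\eta(\mu)=\sup_{X\in\Pi(\mu)}F_\eta(X).$$
We have two bounds:
$$F_\eta(X)\le C\Big(1+\sum_i\operatorname{tr}K_i\Big)-\tfrac12\mathbb E|X_0|^2,\qquad F_\eta(\mu)\ge-C_\eta\quad(\eta>0).\tag{9}$$
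The first holds because Gaussians maximize entropy for a given covariance. For the second, take independent $X_i$ and $X_0=0$.

Steps 2–5 prove that for every $\mu\in\mathcal P$ there is $X\in\Pi(\mu)$ with
$$F_0(X)\ge\log I_G+\sum_ic_ih(\mu_i).\tag{10}$$

### Step 2. Gaussian marginals

Let $\mu_i=\gamma_{K_i}$. Maximize $F_0(Z)$ over centered Gaussian $Z\in\Pi(\mu)$ with covariance $\Sigma>0$. A maximizer exists, by (9) and because $h(Z)\to-\infty$ as $\det\Sigma\to0$.

Put $R_j=(L_j\Sigma L_j^T)^{-1}$. Stationarity gives symmetric matrices $A_i$ such that
$$Q+\tfrac12\sum_jd_jL_j^TR_jL_j=\tfrac12\sum_ic_iB_i^TA_iB_i.\tag{11}$$
They are positive definite, since $Q_{ii}\ge0$ and $R_0>0$. By (11), the integrand of $J$ for the functions $g_{A_i}$ and $g_{R_j}$ ($j\ge1$) is $g_{R_0}$. Using (7) and (11), we get
$$\log I_G\le\sum_jd_j\log\int g_{R_j}-\sum_ic_i\log\int g_{A_i}\le F_0(Z)-\sum_ic_ih(\gamma_{K_i}).$$
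This is (10) for Gaussian marginals.

### Step 3. Doubling

Fix $\eta>0$ and put $\Phi(\mu)=\sum_ic_ih(\mu_i)-F_\eta(\mu)$.

Let $Y_i,Y_i'$ be independent with law $\mu_i$, and put $Y_i^\pm=(Y_i\pm Y_i')/\sqrt2$. Let $\mu_i^+$ be the law of $Y_i^+$. Let $\mu_i^w$ be the conditional law of $Y_i^-$ given $Y_i^+=w_i$, and let $K_i^w$ be its covariance. Each $\mu_i^w$ is even, and
$$2h(\mu_i)=h(\mu_i^+)+\int h(\mu_i^w)\,d\mu_i^+,\qquad\operatorname{Cov}\mu_i^+=K_i=\int K_i^w\,d\mu_i^+ .$$
In particular, $\mu^+$ and almost every $\mu^w$ belong to $\mathcal P$.

Choose $X^+\in\Pi(\mu^+)$ within $\varepsilon$ of optimal for $F_\eta$. Given $X^+=w$, choose $X^-\in\Pi(\mu^w)$ within $\varepsilon$ of optimal. This can be done measurably in $w$ by the Jankov–von Neumann selection theorem. By (9), $X^-$ is square-integrable.

Both $X=(X^++X^-)/\sqrt2$ and $X'=(X^+-X^-)/\sqrt2$ belong to $\Pi(\mu)$, and
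$$Q(X)+Q(X')=Q(X^+)+Q(X^-).$$
Let a tilde denote the addition of independent noise $\sqrt\eta\,G$. The rotation preserves the joint law of the two noises. Subadditivity of entropy and conditioning give
$$h(L_j\tilde X)+h(L_j\tilde X')\ge h(L_j\tilde X^+,L_j\tilde X^-)\ge h(L_j\tilde X^+)+h(L_j\tilde X^-\mid X^+).$$
Consequently,
$$2\Phi(\mu)\le\Phi(\mu^+)+\mathbb E\,\Phi(\mu^{X^+})+2\varepsilon.\tag{12}$$

### Step 4. A strictly convex penalty

Define
$$\psi(K)=\operatorname{tr}\big[(I+K)^{-1}-K\big],\qquad\Psi(\mu)=\Phi(\mu)+\eta\sum_i\psi(K_i),\qquad S=\sup_{\mathcal P}\Psi .$$
By (9),
$$\Psi(\mu)\le C'_\eta+\sum_i\big(\tfrac{c_i}2\log\det K_i-\eta\operatorname{tr}K_i\big).$$
So $S$ is finite, and there is a maximizing sequence along which $K_i\to K_i^*>0$. All limits in this step are along that sequence.

Letting $\varepsilon\to0$ in (12) yields
$$\eta\sum_i\Big(\int\psi(K_i^w)\,d\mu_i^+-\psi(K_i)\Big)\le2\big(S-\Psi(\mu)\big)\to0 .$$
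The Hessian of $\psi$ is positive definite. Hence, for $K$ in a compact set and all $K'\ge0$,
$$\psi(K')-\psi(K)-\langle\nabla\psi(K),K'-K\rangle\ge c\min\big(|K'-K|^2,|K'-K|\big).$$
Since $K_i^w$ has mean $K_i$, it follows that $\int|K_i^w-K_i^*|\,d\mu_i^+\to0$.

Fix $i$ and $v\in\mathbb R^{n_i}$. Let $\chi$ be the characteristic function of $\langle v,Y_i\rangle$, and put $\sigma^2=\langle K_i^*v,v\rangle$. Conditioning on $Y_i^+$ gives, uniformly in $t$,
$$\chi'(t)^2-\chi(t)\chi''(t)=\mathbb E\big[\langle v,Y_i^-\rangle^2e^{\mathrm i\sqrt2\,t\langle v,Y_i^+\rangle}\big]=\sigma^2\chi(t)^2+o(1).$$
Let $[0,t_0]\subset[0,1]$ be the largest interval on which $|\chi|\ge\frac12e^{-\sigma^2/2}$. There $(\log\chi)''=-\sigma^2+o(1)$. Since $\chi(0)=1$ and $\chi'(0)=0$, we get $\log\chi(t)=-\sigma^2t^2/2+o(1)$ on $[0,t_0]$. Hence $t_0=1$ eventually, and $\chi(1)\to e^{-\sigma^2/2}$.

Thus $\mu_i\to\gamma_{K_i^*}$ weakly. The second moments converge, so the convergence also holds in the Wasserstein distance $W_2$.

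Let $Z$ be the Gaussian vector of Step 2 for $K^*$. By gluing optimal couplings, $Z$ is an $L^2$ limit of vectors in $\Pi(\mu)$. Entropy after adding a fixed nondegenerate Gaussian noise is continuous in $W_2$ (see [PW]). Therefore
$$\liminf F_\eta(\mu)\ge F_\eta(Z)\ge F_0(Z).$$
Together with $h(\mu_i)\le h(\gamma_{K_i})$ and Step 2, this gives $S\le-\log I_G+\eta N$.

### Step 5. Removing the noise

Fix $\mu\in\mathcal P$. Step 4 shows that
$$F_\eta(\mu)\ge\log I_G+\sum_ic_ih(\mu_i)-\eta\Big(N+\sum_i\operatorname{tr}K_i\Big).$$
Choose $X^\eta\in\Pi(\mu)$ within $\eta$ of optimal. By (9), these vectors are bounded in $L^2$. Along a subsequence $\eta\to0$, they converge in law to some $X\in\Pi(\mu)$.

The term $\mathbb EQ'$ converges, because the marginals $\mu_i$ are fixed. The term $-\mathbb E|X_0|^2$ and the entropies are upper semicontinuous under weak convergence with bounded second moments. So $X$ satisfies (10).

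### Step 6. Return to functions

First let the $f_i$ be bounded with bounded support, and allow arbitrary barycenters $b=(b_i)$. Translating (10) gives a vector $X$ with $X_i\sim\hat f_i$ and
$$F_0(X)\ge\log I_G+Q'(b)+\sum_ic_ih(\hat f_i).$$
In particular, every $h(L_jX)$ is finite.

Let $u_0$ be the integrand in the numerator of $J(f,u)$. We may assume it is integrable. By definition,
$$\sum_jd_j\log u_j(L_jx)=Q(x)+\sum_ic_i\log f_i(x_i).$$
Gibbs' inequality says that $\log\int u_j\ge h(L_jX)+\mathbb E\log u_j(L_jX)$. Summing over $j$ with weights $d_j$, we find
$$\sum_jd_j\log\int u_j\ge F_0(X)+\sum_ic_i\,\mathbb E\log f_i(X_i)\ge\log I_G+Q'(b)+\sum_ic_i\log\int f_i .$$
That is, $J(f,u)\ge e^{Q'(b)}I_G$.

For general centered inputs, apply this to $\min(f_i,R)1_{\{|x|\le R\}}$ and let $R\to\infty$. The barycenters tend to $0$, and monotone convergence gives $J(f,u)\ge I_G$. ∎
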